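# An efficient approximation scheme for Bayesian online selection in every laminar matroid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elements with independent random values arrive in a known order, and an online policy must select an independent set of a laminar matroid. Approximation schemes for the best online policy were known only under restrictions on the laminar family or the arrival order. We give a $(1-\varepsilon)$-approximation for every laminar matroid and every order, in time $g(\varepsilon)$ times a fixed polynomial. We also show that the problem is strongly NP-hard and has no fully polynomial scheme unless P = NP.

## 1. Introduction

A laminar matroid on $E=\{1,\dots,n\}$ is given by a laminar family of sets $B$ with integer capacities $c(B)$. A set $I$ is independent if $|I\cap B|\le c(B)$ for all $B$.

In *Bayesian online selection*, the elements arrive in the order $1,\dots,n$. Their values $v_t\ge0$ are independent and have explicitly given, finitely supported rational distributions. A *policy* sees $v_t$ and must immediately select or reject $t$, keeping the selected set independent. It may use random coins. Its *value* is the expected total value selected, and $\mathrm{OPT}$ is the largest value of a policy.

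### Previous results

- The matroid prophet inequality of Kleinberg and Weinberg [7] gives a $1/2$-approximation. To my knowledge, this was the best guarantee for general laminar instances.
- Anari, Niazadeh, Saberi and Shameli [1] gave a polynomial-time approximation scheme (PTAS) for families of constant depth, and another for "production-constrained" instances. They left open whether the laminar problem is hard in any sense.
- DeHaan and Pashkovich [4], addressing a question of Gupta, gave a PTAS when the elements of each set arrive consecutively. They also allow each element to lie in a constant number of sets that violate this condition. For graphic matroids they proved PSPACE-hardness of approximation within some constant.

The schemes in [1, 4] need concentration of the number of selected elements. DeHaan and Pashkovich showed that, for general orders, this number can be anti-concentrated under the optimal policy. They identified this as a roadblock to the general problem.

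### New results

**Theorem 1.** For every laminar matroid, every arrival order and every $\varepsilon\in(0,1)$, a policy of value at least $(1-\varepsilon)\mathrm{OPT}$ can be computed and run in time $g(\varepsilon)\cdot|\text{input}|^{O(1)}$, where
$$g(\varepsilon)=2^{2^{O(\varepsilon^{-1}\log(2/\varepsilon))}}.$$

The exponent of the input size does not depend on $\varepsilon$, as it does in [1, 4].

Let $\mathrm{LP}_L$ be the relaxation from [1, 4] in which capacities at most $L$ hold always and larger capacities hold in expectation. It is defined in Section 2.

**Theorem 2.** Uniformly over all instances, as $L\to\infty$,
$$\mathrm{OPT}\le \mathrm{LP}_L\le\Big(1+O\Big(\frac{\log\log L}{\log L}\Big)\Big)\mathrm{OPT}.$$

**Theorem 3.** Computing $\mathrm{OPT}$ is strongly NP-hard, even for truncations of partition matroids with unit capacities. In time polynomial in the input size and $1/\varepsilon$, one cannot estimate $\mathrm{OPT}$ within a factor $1\pm\varepsilon$ unless P = NP. Nor can one compute and run a $(1-\varepsilon)$-optimal policy in that time unless NP = RP.

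### Method

Our method can be described in terms of the structure theory of Fife and Oxley [6]. They show that laminar matroids are exactly the matroids built from coloops by direct sums and truncations, and that capacities strictly increase along chains of the canonical presentation.

Online selection decomposes over direct sums, so the difficulty lies in the truncations. We show that truncations of large rank can be replaced by *budgets fixed in advance*. Strictly increasing capacities keep all errors independent of the depth.

To fix the budgets, we summarize a policy's use of capacity by a random variable of small entropy. We then make the policy commit to this summary before it sees any value. This step uses Marton's coupling [8], and the choice of summary is inspired by correlation rounding [2]. A later exchange argument is in the spirit of swap rounding [3].

## 2. Preliminaries

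Throughout, $L$ is an integer larger than a suitable absolute constant, and
$$\ell=\lceil\log_2L\rceil,\qquad K=L^{0.9}.$$
Constants in $O(\cdot)$ are absolute. The rank function is $r$, and the entropy $H$ uses natural logarithms.

**Bins.** Delete all loops. As in [6, Section 2], remove each set $B$ with $c(B)\ge|B|$, and each set that has a proper superset in the family of no larger capacity. Add all singletons, with capacity 1. Finally, add a dummy element of value 0, and add the whole ground set with the non-binding capacity $n+L$. None of this changes $\mathrm{OPT}$.

Call the resulting sets *bins*. They form a rooted tree, and $B^+$ denotes the parent of $B$. We have
$$c(B)<c(B')\quad\text{whenever } B\subsetneq B' \text{ are non-singleton bins.}\tag{1}$$
The *blocks* are the maximal bins of capacity at most $L$. They partition $E$.

**Profiles.** A *policy on a bin $D$* sees only the values in $D$ and selects an independent set $A\subseteq D$. Its *load* is $|A|$, and its *profile* is $x(t,a)=\Pr(v_t=a,\ t\in A)$. For any vector indexed in this way, put
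$$x(B)=\sum_{t\in B}\sum_a x(t,a),\qquad \operatorname{val}(x)=\sum_{t,a}a\,x(t,a).$$

A policy on $D$ can be *projected* onto a bin $P\subseteq D$: simulate it with private samples in place of the values outside $P$. This preserves the profile on $P$ and the law of $A\cap P$. Projections onto disjoint bins can be run independently.

**The relaxation.** $\mathrm{LP}_L$ is the maximum of $\operatorname{val}(x)$, where $x$ is the combined profile of one policy per block and $x(B)\le c(B)$ for every bin. Projecting an optimal policy shows that $\mathrm{OPT}\le\mathrm{LP}_L$.

Apart from standard inequalities, we use one external result.

**Ex-ante bound.** If $0\le z(t,a)\le\Pr(v_t=a)$ for all $t,a$, and $z(B)\le c(B)$ for all bins, then
$$\operatorname{val}(z)\le4\,\mathrm{OPT}.\tag{2}$$

Indeed, laminar constraints are totally unimodular, so $(z(\{t\}))_t$ lies in the matroid polytope. Suppose elements are independently active, with a probability vector in that polytope. Feldman, Svensson and Zenklusen [5] give an online rule that sees only activity and selects each active element with probability at least $1/4$. Declaring $t$ active with probability $z(t,a)/\Pr(v_t=a)$ when $v_t=a$ gives (2).

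## 3. Plans

Put $h(B)=\lceil c(B)^{0.99}\rceil$. A bin $P$ is *eligible* if $c(P)\le L$ and $c(P^+)>K$. An *option* for an eligible bin $P$ is a budget $y_P\in[0,L]$ together with a policy on $P$ such that

- its expected load is at most $y_P$, and
- its load is always at most $y_P+h(P^+)$.

A *plan* is a partition of $E$ into eligible bins, called parts, with an option for each. Its value is the sum of the values of these policies.

A bin that properly contains a part is an *upper bin*. It is a union of parts and has capacity greater than $K$. Every other bin lies inside a part. Write $y(B)=\sum_{P\subseteq B}y_P$. A plan is an *$s$-plan* if $y(B)\le(1+s/\ell)c(B)$ for every upper bin $B$.

**Lemma 4.** A 2-plan of value $V$ yields a policy of value at least $(1-O(1/\ell))V$.

*Proof.* Run the policies of the parts independently, and call their selections proposals. Keep each proposal independently with probability $1-6/\ell$. Select a kept proposal if doing so preserves independence.

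Condition on all values and coins of the policy of one part $P_0$, and suppose it proposes $t$. Only an upper bin can block $t$. Fix an upper bin $B\ni t$, and write $c=c(B)$ and $h=h(B)$. The load $X_P$ of each part $P\subseteq B$ is at most $y_P+h$.

For $P\ne P_0$, choose $\theta_P\in[0,1]$ so that $X'_P=X_P+\theta_P(y_P+h-X_P)$ has mean $y_P$. Then $X_P\le X'_P\le y_P+h$, and so $\operatorname{Var}X'_P\le hy_P$. The total variance is at most $2ch$. The one-sided Bernstein inequality gives
$$\Pr\Big(\sum_{P\subseteq B,\,P\ne P_0}(X'_P-y_P)\ge c/\ell\Big)\le e^{-c/(5h\ell^2)}.$$

Outside this event, $B$ contains at most $(1+3/\ell)c+h\le(1+4/\ell)c$ proposals. The expected number kept is then at most $(1-2/\ell)c$. By Hoeffding's inequality, the probability that at least $c$ proposals other than $t$ are kept is at most $e^{-4c/\ell^2}$.

Since $c>K$, we have $\ell=O(\log c)$, so the two error terms sum to at most $c^{-2}$. By (1), the upper bins containing $t$ have distinct capacities. Hence a kept proposal is blocked with probability at most $\sum_{c>K}c^{-2}\le1/\ell$. ∎

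## 4. Two ways to modify a policy

### Capping a policy of small expected load

**Lemma 5.** Let a policy on a bin $D$ have profile $x$ with $x(D)\le\mu$, where $\mu\ge1$. Then some policy on $D$ has profile between $(1-O(1/\ell))x$ and $x$, and load always at most $\mu\ell^3$.

*Proof.* Let $\kappa=\lfloor\mu\ell^3\rfloor$. Run independent projections onto the maximal bins in $D$ of capacity at most $\kappa$. Keep each proposal independently with probability $1-2/\ell$, and select the first $\kappa$ kept proposals. The selected set is independent, because every bin in $D$ either lies within one projection or has capacity greater than $\kappa$.

Condition on the run of a projection that proposes $t$. By Markov's inequality, the other projections make at least $\kappa/\ell$ proposals with probability at most $\mu\ell/\kappa$. The projection containing $t$ makes at most $\kappa$ proposals. By Chebyshev's inequality, at least $(1-1/\ell)\kappa$ of its other proposals are kept with probability at most $\ell^2/\kappa$.

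Both probabilities are $O(1/\ell)$. If neither event occurs and $t$ is kept, then $t$ is selected. ∎

### Committing in advance

The next lemma is the main step.

**Lemma 6.** Let $D$ be a block, and let $\pi$ be a policy on $D$ with output $A$ and profile $x$, where $x(D)\ge L^{0.98}$. Let $T$ be a function of $A$ with $H(T)\le L^{0.3}\ell$.

Then there is a policy on $D$ that draws a variable $T^*$ before the first arrival, builds an auxiliary set $S$, and selects a set $\hat A$, such that:

(a) $(T^*,S)$ has the same law as $(T,A)$.

(b) $|\hat A\setminus S|\le L^{0.7}$ always.

(c) Its value is at least $(1-O(\log\ell/\ell))\operatorname{val}(x)-\operatorname{val}(z)$ for some $z\ge0$ with
$$z(t,a)\le\frac{\Pr(v_t=a)}{\ell},\qquad z(B)\le\frac{c(B)}{\ell}\ \text{ for all bins } B\subseteq D,\qquad z(D)\le\frac{x(D)}{\ell}.\tag{3}$$

*Proof.* A subscript $<t$ restricts a set to the elements arriving before $t$.

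**Step 1: a coupling.** Whenever the conditioning event has positive probability, define
$$q_t(I,a)=\Pr(t\in A\mid A_{<t}=I,\ v_t=a),$$
$$p_t(I)=\Pr(t\in A\mid A_{<t}=I),\qquad p_t(I,\tau)=\Pr(t\in A\mid A_{<t}=I,\ T=\tau).$$

Draw $T^*$ from the law of $T$. We build $S$ and a *wish set* $W$ online. At time $t$, write $p=p_t(S_{<t})$ and $p'=p_t(S_{<t},T^*)$. Put $t$ in $W$ with probability $q_t(S_{<t},v_t)$. Since $v_t$ is independent of the past, this has probability $p$ given the past. Then:

- If $p'\le p$, put $t$ in $S$ only if $t\in W$, and in that case with probability $p'/p$.
- If $p'>p$, put $t$ in $S$ if $t\in W$, and otherwise with probability $(p'-p)/(1-p)$.

Given the past, $t$ enters $S$ with probability $p'$. This proves (a), and in particular $S$ is independent. As $S_{<t}$ has the law of $A_{<t}$ and is independent of $v_t$, we also have
$$\Pr(v_t=a,\ t\in W)=x(t,a),\qquad t\in W\ \Rightarrow\ S_{<t}\cup\{t\}\text{ is independent}.\tag{4}$$

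Let $R=W\setminus S$. Given the past, $t\in R$ with probability $(p-p')^+$. The binary relative entropy satisfies $\operatorname{kl}(p'\|p)\ge(p-p')^2/(2p)$ for $p'\le p$. By (a) and the chain rule for mutual information,
$$\sum_t\mathbb E\operatorname{kl}(p'\|p)=I(A;T)=H(T).$$
Also $\sum_t\mathbb Ep=x(D)\le L$. The Cauchy–Schwarz inequality gives
$$\mathbb E|R|\le\sum_t\mathbb E\sqrt{2p\operatorname{kl}(p'\|p)}\le\sqrt{2L\,H(T)}\le L^{0.66}.\tag{5}$$

Although $R$ is small, it may carry much of the value, so we cannot simply discard it.

**Step 2: isolating the region where $R$ is dense.** Put $\beta=\ell^{-4}$, $\gamma=\ell^{-7}$ and $\rho(B)=\mathbb E|R\cap B|$. For the rest of the proof, all bins lie inside $D$.

Let $Z_0=\emptyset$. For $j\ge1$, call a bin $B$ *$j$-hot* if
$$\rho(B)+r(B\cap Z_{j-1})>\gamma c(B),$$
and let $Z_j$ be the union of the $j$-hot bins. By induction, every $j$-hot bin is $(j+1)$-hot, so the sets $Z_j$ increase.

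Let $s_j$ be the total capacity of the maximal $j$-hot bins, with $s_0=0$. Each maximal $(j-1)$-hot bin lies in exactly one maximal $j$-hot bin. Summing the defining inequality over the maximal $j$-hot bins therefore gives $\gamma s_j\le L^{0.66}+s_{j-1}$. Hence
$$r(Z_j)\le s_j\le L^{0.66}(2/\gamma)^j.$$

Let $J$ be the largest integer with $(2/\gamma)^J\le L^{0.03}$, so $J=\Theta(\ell/\log\ell)$. Choose $j\in\{1,\dots,J\}$ so that $Z_j\setminus Z_{j-1}$ carries at most a $1/J$ fraction of $\operatorname{val}(x)$. Put $Z=Z_{j-1}$ and $Z'=Z_j$.

Call a bin *cold* if it is not contained in $Z'$. Then
$$r(Z)\le L^{0.69},\qquad \rho(B)+r(B\cap Z)\le\gamma c(B)\quad\text{for every cold }B.\tag{6}$$

**Step 3: the policy.** Alongside Step 1, run $\pi$ itself on the true values, and let $U$ be the part of its output in $Z$. The *candidates* are the elements of $U\cup(W\setminus Z')$. By (4), the candidates have profile $x$ outside $Z'\setminus Z$.

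There is an *alarm* at $t$ if $|R_{<t}|\ge L^{0.69}$, or if some cold bin $B\ni t$ has $|R_{<t}\cap B|>\beta c(B)$.

Using fresh coins, *keep* each element independently with probability $1-2/\ell$. Select $t$ if it is a kept candidate, there is no alarm at $t$, and selecting it preserves independence.

Every selected element outside $S$ lies in $U$ or $R$. There are at most $L^{0.69}$ in $U$ by (6), and at most $L^{0.69}+1$ in $R$ because of the alarm. This proves (b).

**Step 4: the loss from alarms.** Define
$$z(t,a)=\Pr(v_t=a,\ t\text{ is a candidate, and there is an alarm at }t).$$
We verify (3).

Call a cold bin $B$ *overrun* if $|R\cap B|>\beta c(B)$. For any bin $B$, let $F(B)$ be the event that $|R|\ge L^{0.69}$ or some cold bin containing $B$ is overrun.

Group the cold bins containing $B$ by the value of $\lfloor\log_2c\rfloor$. There are at most $\ell+1$ groups. If a member of a group is overrun, then its largest member $B^*$ has $|R\cap B^*|>\beta c(B^*)/2$. By (5), (6) and Markov's inequality,
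$$\Pr F(B)\le L^{-0.03}+2(\ell+1)\gamma/\beta=O(\ell^{-2}).$$

An alarm at $t$ implies $F(\{t\})$, and the alarm is independent of $v_t$. This gives the first bound in (3).

If $B\subseteq Z'$, then every cold bin meeting $B$ contains $B$, and all candidates in $B$ lie in $U$. So $z(B)\le c(B)\Pr F(B)$.

Now let $B$ be cold. Candidates outside $R$ lie in $U\cup S$, so any bin $B'$ contains at most $2c(B')$ of them. If $F(B)$ fails, each element of $B$ with an alarm lies in an overrun bin inside $B$. The maximal such bins have total capacity at most $|R\cap B|/\beta$. Hence
$$z(B)\le\rho(B)+2c(B)\Pr F(B)+2\rho(B)/\beta=O(\ell^{-2})\,c(B).$$
This gives the second bound in (3). The same count in $D$ gives the third:
$$z(D)\le\mathbb E|R|+2L\Pr(|R|\ge L^{0.69})+2\,\mathbb E|R|/\beta=O(L^{0.97})\le x(D)/\ell.$$

**Step 5: the loss from blocking.** Condition on everything except the coins that decide which elements are kept. Let $t$ be a candidate with no alarm, and let $B\ni t$ be a bin of capacity $c$. There are three cases.

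- *$B\subseteq Z'$.* All candidates in $B$ lie in the independent set $U$, so $B$ does not block $t$.

- *$B$ is cold and $c<1/\beta$.* By (6), $B\cap Z=\emptyset$. Since there is no alarm, $R_{<t}\cap B=\emptyset$. Thus $t\in W$, and all earlier selections in $B$ lie in $S_{<t}$. By (4), $B$ does not block $t$.

- *$B$ is cold and $c\ge1/\beta$.* At most $(\beta+\gamma)c\le c/\ell$ earlier selections in $B$ lie outside $S$. So $B$ blocks $t$ only if at least $(1-1/\ell)c$ elements of $S_{<t}\cap B$ are kept. Since $|S\cap B|\le c$, Hoeffding's inequality bounds this probability by $e^{-2c/\ell^2}$.

By (1), $t$ is blocked with probability at most $\sum_{c\ge\ell^4}e^{-2c/\ell^2}\le1/\ell$. So $t$ is selected with probability at least $1-3/\ell$. The value of the policy is therefore at least
$$(1-3/\ell)(1-1/J)\operatorname{val}(x)-\operatorname{val}(z),$$
which proves (c). ∎

## 5. Near-optimal plans exist

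**Proposition 7.** There is a 1-plan of value at least $(1-O(\log\ell/\ell))\,\mathrm{LP}_L$.

*Proof.* Take block policies attaining $\mathrm{LP}_L$, with combined profile $x$.

If a block $D$ has $x(D)<L^{0.98}$, make it a part with budget $x(D)$, and apply Lemma 5 with $\mu=L^{0.98}$. This gives an option, since $L^{0.98}\ell^3\le L^{0.99}\le h(D^+)$. Put $z=0$ on $D$.

Now fix a block $D$ with $x(D)\ge L^{0.98}$, and let $A$ be the output of its policy. The *pieces* of $D$ are the maximal bins in $D$ of capacity at most $K$. Since $c(D)\ge x(D)>K$, every piece $P$ is eligible, and $h(P^+)\ge L^{0.89}$. The pieces will be the parts in $D$.

**A summary of small entropy.** Let $X_P=|A\cap P|$. Query these numbers by the following rule: while some unqueried piece has
$$\mathbb E[X_P\mid\text{answers so far}]\ge L^{0.7},$$
query the first such piece. Let $T$ be the transcript.

Each answer has conditional mean at least $L^{0.7}$, and the answers sum to at most $L$. So the expected number of queries is at most $L^{0.3}$. Each answer has at most $K+1$ possible values, and the chain rule gives $H(T)\le L^{0.3}\ell$.

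Write $\mu_P(\tau)=\mathbb E[X_P\mid T=\tau]$. Given $T=\tau$, a queried piece has $X_P=\mu_P(\tau)$, and an unqueried piece has $\mu_P(\tau)<L^{0.7}$.

**Options for each transcript.** Apply Lemma 6. Since $T^*$ is drawn in advance, conditioning on $T^*=\tau$ gives a policy. Project it onto each piece $P$, with budget
$$y_P(\tau)=\mu_P(\tau)+\mathbb E\big[|(\hat A\setminus S)\cap P|\ \big|\ T^*=\tau\big]\le2K.$$
By Lemma 6(a), the expected load of the projection is at most $y_P(\tau)$.

If $P$ is queried in $\tau$, the load is always at most $\mu_P(\tau)+L^{0.7}$. If $P$ is unqueried, the expected load is at most $2L^{0.7}$, and we apply Lemma 5 to cap the load at $2L^{0.7}\ell^3\le h(P^+)$. In both cases we obtain an option $o_P(\tau)$.

A *configuration* picks one of the options $o_P(\tau)$ for each piece, possibly with different $\tau$ for different pieces. Call it *admissible* if $y(B)\le c(B)+L^{0.7}$ for every bin $B\subseteq D$ that properly contains a piece.

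By Lemma 6(b), using the same $\tau$ for all pieces is admissible. Drawing this $\tau$ from the law of $T$ gives a distribution on admissible configurations with
$$\mathbb E\,y(D)\le x(D)+L^{0.7},\qquad \mathbb E[\text{value}]\ge(1-O(\log\ell/\ell))\operatorname{val}(x|_D)-\operatorname{val}(z|_D).\tag{7}$$

**Equalizing the total budget.** Consider all distributions on admissible configurations that have the same marginal on every piece as this one. They all satisfy (7). There are finitely many configurations, so we can choose such a distribution minimizing $\mathbb E[y(D)^2]$. We claim that any two configurations in its support satisfy $|y(D)-y'(D)|\le2K$.

Suppose instead that $y(D)-y'(D)>2K$. Starting at $D$, move to a child $B$ with $y(B)-y'(B)>2K$ as long as one exists. The walk never reaches a piece, because budgets of pieces lie in $[0,2K]$. So its last bin has a child $B_0$ with
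$$0<y(B_0)-y'(B_0)\le2K.$$

Exchange the options of the two configurations on all pieces in $B_0$. For a bin inside $B_0$ or disjoint from it, the two totals are exchanged or unchanged. For a bin on the walk, both new totals lie strictly between the old ones, and their sum is unchanged. So both new configurations are admissible.

Moving a little probability from the old pair to the new pair preserves the marginals and decreases $\mathbb E[y(D)^2]$. This contradiction proves the claim.

Choose the most valuable configuration in the support. Its value is at least the bound in (7), and
$$y(D)\le x(D)+L^{0.7}+2K\le(1+1/\ell)\,x(D).$$

**Combining the blocks.** An upper bin inside a block has $y(B)\le c(B)+L^{0.7}\le(1+1/\ell)c(B)$. Any other upper bin is a union of blocks, so $y(B)\le(1+1/\ell)x(B)\le(1+1/\ell)c(B)$. We therefore have a 1-plan.

Combine the vectors $z$ of all blocks. By (3), $\ell z$ satisfies the hypotheses of (2); for a union of blocks, use $\ell z(B)\le x(B)\le c(B)$. Thus $\operatorname{val}(z)\le4\,\mathrm{OPT}/\ell\le4\,\mathrm{LP}_L/\ell$. Summing the values over the blocks completes the proof. ∎

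Proposition 7 and Lemma 4 give $\mathrm{OPT}\ge(1-O(\log\ell/\ell))\mathrm{LP}_L$. **This proves Theorem 2.**

## 6. Computing options

The best option with a given budget can be found by a linear program of size $|\text{input}|^{O(L)}$, as in [1]. That would suffice for a PTAS. The next lemma removes $L$ from the exponent.

**Lemma 8.** Consider an instance whose bins satisfy (1) and whose root has capacity at most $L$. Let $y\in[0,L]$ be rational, and let $1/\varepsilon\ge2$ be an integer. Let $\Phi$ be the best value of a policy with expected load at most $y$.

In time $2^{O(L^2\log(L/\varepsilon))}|\text{input}|^{O(1)}$, one can compute a policy with expected load at most $y$ and a number $\lambda$, such that both $\lambda$ and the value of the policy are $(1\pm O(\varepsilon))\Phi$.

*Proof.* A one-element instance is trivial, so assume that the root is not a singleton.

For $s\le1$, let $f(s)$ be the maximum of $\operatorname{val}(z)$ over vectors with $0\le z(t,a)\le\Pr(v_t=a)$ and total mass at most $s$. A maximizer is found greedily. Propose elements independently with that profile, and select the first proposal. This has expected load at most $s$ and value at least $(1-s)f(s)$.

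If $y\le\varepsilon$, then $\Phi\le f(y)$, and we are done with $\lambda=f(y)$. So assume $y>\varepsilon$, which gives $f(\varepsilon)\le2\Phi$.

Let $w$ be the largest number with $\sum_t\Pr(v_t\ge w)\ge\varepsilon$. Then
$$\sum_t\Pr(v_t>w)<\varepsilon,\qquad \varepsilon w\le2\Phi,\qquad \sum_t\mathbb E[v_t\mathbf 1_{v_t>w}]\le2\Phi.\tag{8}$$
Discarding values at most $\varepsilon^2w/L$ costs at most $\varepsilon^2w\le2\varepsilon\Phi$. Split $(\varepsilon^2w/L,\,w]$ into $q=O(\varepsilon^{-1}\log(L/\varepsilon))$ *classes*, so that values in one class differ by a factor at most $1+\varepsilon$.

**Step 1: few active elements suffice.** Put $\delta=\varepsilon/(2L^2)$ and $\Lambda=4/(\delta\varepsilon)$.

For each class $Q$, give $t$ the weight $\Pr(v_t\in Q)$, and scan the elements from last to first. *List* $t$ for $Q$ unless some non-singleton bin $B\ni t$ already has listed weight at least $\Lambda^{c(B)}$. In that case, record such a bin as $B(t,Q)$. The listed weight of a non-singleton bin $B$ never exceeds $2\Lambda^{c(B)}$.

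Call $t$ *active* if $v_t>w$, or if $v_t$ lies in a class for which $t$ is listed. The expected number of active elements is at most $G=1+2q\Lambda^L$.

We claim that some policy selecting only active elements has expected load at most $y$ and value at least $(1-O(\varepsilon))\Phi$.

Simulate a policy attaining $\Phi$, and let $A$ be its output with the small values discarded. Propose every active element of $A$. When an inactive $t\in A$ arrives, with $v_t\in Q$, put $B_t=B(t,Q)$ and mark each child of $B_t$ independently with probability $\delta$. Use fresh marks for each $t$. Let $e(t)$ be the first later element that is listed for $Q$, has value in $Q$, and lies in a child marked for $t$. Propose $e(t)$ if it exists.

Select each proposal that preserves independence. The load is at most $|A|$.

*Replacements usually exist.* Write $c=c(B_t)$. For a child $C$ of $B_t$, let $u_C$ be the weight of its elements that arrive after $t$ and are listed for $Q$. Then $\sum_Cu_C\ge\Lambda^c$. By (1), $u_C\le2\Lambda^{c-1}$, and this also holds for singleton children. One of these elements of $C$ has value in $Q$ with probability at least
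$$1-e^{-u_C}\ge\tfrac12\min(1,u_C)\ge u_C/(4\Lambda^{c-1}).$$
So, given the history up to the arrival of $t$, the element $e(t)$ fails to exist with probability at most $e^{-\delta\Lambda/4}\le\varepsilon$.

*Replacements usually fit.* Say there is a *clash* if, for some $t$, the child of $B_t$ containing $e(t)$ also contains an element of $A$ or some $e(t')$ with $t'\ne t$.

Condition on all values and on $A$. For a given $t$, condition also on the marks made for the other elements. At most $2L$ children of $B_t$ could cause a clash, and each is marked with probability $\delta$. A union bound over $t$ shows that, given the values and $A$, a clash has probability at most $2L^2\delta=\varepsilon$.

Without a clash, the proposals are distinct and form an independent set. To see this, fix a bin $B$. If $e(t)\in B\subsetneq B_t$ for some $t$, then $B$ contains only one proposal. Otherwise $e(t)\in B$ implies $t\in B_t\subseteq B$, so $B$ contains at most $|A\cap B|$ proposals.

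The value is thus at least $\big(\frac{1-\varepsilon}{1+\varepsilon}-\varepsilon\big)\,\mathbb E\sum_{t\in A}v_t$. This proves the claim.

**Step 2: few bins matter.** Put $\eta=\varepsilon^2/G$. Call a non-root bin *rare* if its expected number of active elements is at most $\eta$. Call the other bins *retained*. By (1), the tree has at most $L+1$ levels, so the number of retained bins is $b\le1+(L+1)G/\eta$.

Relax the problem by enforcing only the retained constraints, while allowing only active elements to be selected. Assign each selected element to the smallest retained bin containing it. The resulting counts form a sufficient state, and there are at most $(b+1)^L=2^{O(L^2\log(L/\varepsilon))}$ states.

The relaxed problem is a linear program. It has a variable $Y_t(s)$ for the probability of state $s$ before $t$ arrives. For each allowed selection of $t$ with value $a$ in state $s$, it has a variable $X_t(s,a)\in[0,\Pr(v_t=a)Y_t(s)]$. The constraints are conservation of probability and $\sum X_t(s,a)\le y$, and the objective is $\sum aX_t(s,a)$. A solution is executed by selecting with probability $X_t(s,a)/(\Pr(v_t=a)Y_t(s))$.

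Let $\lambda$ be the optimum. By Step 1, $\lambda\ge(1-O(\varepsilon))\Phi$.

Simulate the relaxed policy. Whenever it selects $t$, really select $t$, unless an earlier active element shares a rare bin with $t$. Each rare bin receives at most one element, so the selected set is independent.

The exception has probability at most $\eta$, as seen from the largest rare bin containing $t$, and it is independent of $v_t$. By (8), the loss is at most
$$\eta\sum_t\mathbb E[v_t\mathbf 1_{t\text{ active}}]\le\eta(2\Phi+wG)=O(\varepsilon)\Phi.$$
So the real policy has value between $\lambda-O(\varepsilon)\Phi$ and $\Phi$, which proves the lemma. ∎

## 7. Proof of Theorem 1

We may assume that $\varepsilon$ is small and $1/\varepsilon$ is an integer. Choose $L=2^{O(\varepsilon^{-1}\log(1/\varepsilon))}$ with $\log\ell/\ell\le\varepsilon$.

Round the budgets in Proposition 7 up to multiples of $1/n$. The options remain valid, and the total of each upper bin $B$ grows by at most $1\le c(B)/\ell$. So there is a 2-plan on this grid of value at least $(1-O(\varepsilon))\mathrm{OPT}$.

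For every eligible bin $P$ and every $y\in\{0,1/n,\dots,L\}$, compute an option as follows. Restrict the instance to $P$, and set the capacity of $P$ to $\min\{c(P),\lfloor y\rfloor+h(P^+)\}$. Remove redundant non-singleton bins to restore (1), and apply Lemma 8. This gives an option and a score $\lambda(P,y)$. Both the score and the value of the option are within a factor $1\pm O(\varepsilon)$ of the best value of an option with that budget.

Next, find the 2-plan on the grid with the largest total score, by dynamic programming on the tree. For each bin $B$ and each total budget, store the best score of a partition of $B$ into eligible bins that obeys the plan constraints inside $B$. There are two possibilities:

- $B$ is eligible and is itself a part.
- The tables of its children are combined by knapsack convolution, subject to $y(B)\le(1+2/\ell)c(B)$.

Each table has $O(n^2L)$ entries. The resulting plan has value at least $(1-O(\varepsilon))\mathrm{OPT}$, and we execute it by Lemma 4.

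The total time is $2^{O(L^2\log(L/\varepsilon))}|\text{input}|^{O(1)}$. Rescaling $\varepsilon$ proves Theorem 1. ∎

## 8. Proof of Theorem 3

We reduce from CLIQUE. Take a graph on $\{1,\dots,N\}$ and an integer $k$ with $2\le k\le N$. The matroid has disjoint bins $C_1,\dots,C_N$ of capacity 1, one further element $f$, and total capacity $N-k+1$.

Put $m=4N(N-1)$ and $p=m^{-3}$. A *ticket with bonus $s$* is an element whose value is $2+s$ with probability $p$, and 0 otherwise.

For an ordered pair $(u,u')$ of distinct vertices, a *gadget* consists of two consecutive tickets: one in $C_u$ with bonus 1, and one in $C_{u'}$ with bonus 2. The bonus-2 ticket comes first exactly when $uu'$ is an edge.

The elements arrive in three phases:

1. One element of deterministic value 1 from each $C_u$.
2. All gadgets in some order, followed by fresh copies of the gadgets in the reverse order. Each copy keeps its internal order. There are $m$ tickets in total.
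3. The element $f$, of deterministic value 2.

The tickets have total expected value at most $4mp<1/2$. A policy that takes exactly $N-k$ elements in the first phase can earn at least $N-k+2$. Any other number yields less than $N-k+3/2$.

So an optimal policy leaves one unit of total capacity and a set $S$ of $k$ unused bins. It then takes the first nonzero ticket in these bins, because that ticket is worth at least 3 and waiting is worth less than 3. If there is no such ticket, it takes $f$.

The bins in $S$ contain $b=2k(N-1)$ tickets of each bonus. Let $s_1,\dots,s_{2b}$ be their bonuses in arrival order. The value of the policy is
$$V(S)=N-k+2+\sum_jp(1-p)^{j-1}s_j=N-k+2+3bp-p^2\sum_{i<j}s_j+\xi,$$
where $0\le\xi\le m^3p^3=p^2$.

Let $n_{12}$ count the pairs $i<j$ with $(s_i,s_j)=(1,2)$, and define $n_{21}$ similarly. Then
$$\sum_{i<j}s_j=\binom{2b}2+\binom b2+n_{12},\qquad n_{12}+n_{21}=b^2.$$

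Exchanging every ticket with its copy preserves bins and bonuses, and it reverses the order of any two tickets in different gadgets. Such pairs therefore cancel in $n_{12}-n_{21}$. Each pair of vertices in $S$ has four gadgets, so
$$n_{12}-n_{21}=4\Big(\binom k2-2e(S)\Big),$$
where $e(S)$ is the number of edges inside $S$. Hence
$$V(S)=V_0+4p^2e(S)+\xi$$
for an explicit number $V_0$ depending only on $N$ and $k$.

Put $V_1=V_0+4p^2\binom k2$. If the graph has a $k$-clique, then $\mathrm{OPT}\ge V_1$. Otherwise $\mathrm{OPT}\le V_1-3p^2$. All input numbers have polynomially bounded numerators and denominators, so computing $\mathrm{OPT}$ is strongly NP-hard.

Since $\mathrm{OPT}\le N+3$, an estimate with relative error $\varepsilon=p^2/(N+3)$ distinguishes the two cases, and $1/\varepsilon$ is polynomial in $N$.

Finally, suppose a $k$-clique exists. Any first phase that does not leave exactly a $k$-clique unused loses at least $3p^2$, while a $(1-\varepsilon)$-optimal policy loses at most $p^2$ in expectation. Running its first phase therefore finds a $k$-clique with probability at least $2/3$. If this takes polynomial time, then NP = RP. ∎
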